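\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{Hypo}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\ply}{\Rightarrow}
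\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}
\title{Limit of minimum spanning trees of random graphs\\ with fixed degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an exact stick-breaking construction of the minimum spanning tree of the configuration model with i.i.d.\ edge weights. We deduce that, under an explicit integral condition on the degrees, this tree converges for the Gromov--Hausdorff--Prokhorov topology toward a random real tree built from two Poisson point processes, which we call a $\Theta$-ICMST (inhomogeneous continuum minimum spanning tree). When the degrees are at least two and the distances are more than logarithmic, the condition is necessary and no other compact limit exists. We also determine which ICMST are compact, and compute their dimension under a growth assumption. For power-law degrees with exponent $\tau\in(3,4)$ this proves a conjecture of Goldschmidt, Haas and S\'enizergues, with the same limit for uniform simple graphs and for multiplicative graphs. For the complete graph it answers a question of Addario-Berry and Sen, who asked for a stick-breaking construction of the limit.
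\end{abstract}

\section{Introduction}
Blanc-Renaudie \cite{Graph} found the limits of uniform connected multigraphs with a fixed degree sequence and a fixed surplus, by breaking their cycles and reading the remaining tree from a random word. When the cycles of a supercritical graph are broken at random, what remains is its minimum spanning tree (MST). We show that this tree can also be read from a random word, exactly and whatever the surplus, and we use this to classify its scaling limits.

\subsection{Motivations}
Put i.i.d.\ continuous weights on the edges of a supercritical random graph with $n$ vertices and degree exponent $\tau$. Physicists predicted \cite{Physics} that distances in the MST of the giant component are of order $n^{1/3}$ if $\tau>4$, and of order $n^{(\tau-3)/(\tau-1)}$ if $3<\tau<4$, regardless of the details of the model. This prediction is one of the main reasons for the study of the geometry of critical random graphs \cite{ABG,BDHS,BDW,CKG}, since the long paths of the MST are formed when percolation crosses its critical window.

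Much less is known about the MST than about critical graphs. Addario-Berry, Broutin, Goldschmidt and Miermont \cite{MST} proved that the MST of the complete graph, with distances divided by $n^{1/3}$, converges for the Gromov--Hausdorff--Prokhorov (GHP) topology toward a tree $\M$. Addario-Berry and Sen \cite{ABS} transferred this to random $3$-regular graphs, and asked whether $\M$ has a stick-breaking construction. Broutin and Marckert \cite{BM} built $\M$ recursively from convex minorants of a Brownian path and proved that its Hausdorff dimension is $3$. Angel and S\'enizergues \cite{AS} built an unbounded relative of $\M$ by aggregating Brownian trees.

For $3<\tau<4$, Goldschmidt, Haas and S\'enizergues \cite[Section 1.4]{GHS} conjectured that the MST of the configuration model, or of the uniform graph, with i.i.d.\ degrees converges toward a measured real tree. The closest result is due to Bhamidi and Sen \cite{BS}. For multiplicative graphs with power-law weights they proved Gromov--Hausdorff convergence, and showed that the limit has Minkowski dimension $(\tau-1)/(\tau-3)$. They left open the convergence of the measure and the universality of the limit.

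We treat arbitrary degree sequences, with no moment condition, no regular variation and no bound on the mean degree. The limits form one explicit family, which contains $\M$ and the heavy-tailed trees. Theorems \ref{GHP} and \ref{converse} give a sufficient condition for convergence and its converse, and Corollaries \ref{power} and \ref{complete} answer the questions above. Power laws with $\tau\le 3$ do not fall under our convergence theorems.

\subsection{Overview of the proof}
We use no result on critical percolation. Instead we destroy the graph: we cut its heaviest edge, peel off the leaves that this creates, and repeat. Every step reveals a uniform half-edge, so the whole destruction is driven by one uniform order on the half-edges. Read backwards, it builds the MST one path at a time. The lengths of the first paths and their gluing points converge by a Poisson approximation.

It remains to show that the first paths are close to the whole tree. For this we follow the ancestors of a vertex during the destruction. While $k$ paths remain, the current ancestor moves with probability at most $2/k$, and then makes a geometric number of steps. This bounds the heights. The measure is controlled by exchangeability and by a bound on the probability that two ancestral lines merge. For the converse we find long paths glued on top of each other at a sparse sequence of scales.

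Several ingredients have earlier sources. Cycle-breaking is used for the MST in \cite{MST}, and the cutting of an edge into two leaves is taken from \cite{Graph}. Peeling a configuration model with independent labels on the half-edges is the method of Janson and Luczak \cite{JLcore}. The rule that turns a word into a forest is a variant of the Foata--Fuchs code \cite{FF}, in the form used for $\D$-trees in \cite{Uniform,Cayley}. The growth of the Erd\H os--R\'enyi kernel one edge at a time goes back to \cite{JKLP}. Our height estimates and our use of nested long paths are inspired by \cite{CH,ICRT}.

\paragraph{Plan of the paper:} Section \ref{topo} fixes the topologies. Section \ref{constructions} contains the discrete and the continuum constructions, and Section \ref{results} the main results. Upper bounds are proved in Section \ref{lines} and the lower bound in Section \ref{lowersec}. The theorems are deduced in Section \ref{proofs}. Section \ref{models} deals with simple graphs, power laws, multiplicative graphs and the complete graph.

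\paragraph{Notations:} The letters $c,C$ denote positive constants which may change from line to line. In Sections \ref{lines} and \ref{lowersec} they are absolute. We write $x\asymp y$ for $cx\le y\le Cx$, $(x)_j=x(x-1)\cdots(x-j+1)$, and $|H|$ for the number of vertices of a graph $H$. We omit the superscript $\D$ and the index $n$ when no confusion can arise.

\section{Notions of convergence}\label{topo}
We write $d_H$ and $d_P$ for the Hausdorff and Prokhorov distances. Consider two complete separable metric spaces with Borel probability measures, and all their isometric embeddings in a common space. The infimum of $d_P$ between the two measures is the Gromov--Prokhorov (GP) distance. For compact spaces, the infimum of $d_H$ between the two spaces is the Gromov--Hausdorff (GH) distance, and the infimum of $d_H+d_P$ is the GHP distance. We refer to \cite{ADH,MST} for details. For $a>0$, $aX$ is the space $X$ with distances multiplied by $a$.

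We use the following standard principle \cite[Theorem 3.2]{Bill}. Suppose that $X_{n,k}\to X_k$ weakly as $n\to\infty$, that $X_k\to X$ weakly, and that $\lim_k\limsup_n\proba(d(X_{n,k},X'_n)>\e)=0$ for every $\e>0$. Then $X'_n\to X$ weakly.

\section{Constructions of the MST and of the $\Theta$-ICMST}\label{constructions}
\subsection{The MST of the configuration model}
A degree sequence $\D=(d_1\ge d_2\ge\cdots)$ is a finite sequence of nonnegative integers with even sum. We always assume $d_1\ge3$. The configuration model $G^\D$ is obtained by giving $d_v$ half-edges to the vertex $v$ and matching all half-edges uniformly. Its edges receive i.i.d.\ continuous weights. The minimum spanning forest consists of the edges that are not the heaviest edge of any cycle. The \emph{main component} is the component of largest surplus, with ties broken arbitrarily. We write $M^\D$ for its MST, with the graph distance of this tree.

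\begin{algorithm}\label{algD} \emph{Stick-breaking construction of the minimum spanning forest.}
\begin{compactitem}
\item[-] Give the half-edges i.i.d.\ uniform \emph{labels} in $[0,1]$. Discard the smallest label of each vertex. List the other labels in increasing order and write down the vertex of each. This gives a word $A_1A_2\dots$. The first occurrence of a vertex is its \emph{birth}, and the later ones are \emph{repetitions}.
\item[-] A birth preceded by $x$ births and $y$ repetitions is a \emph{root} with probability $1/(2x+y+1)$ if $y$ is even, and is not a root if $y$ is odd. These choices are independent given the labels.
\item[-] For every birth $A_i$ that is not a root, add the edge $\{A_{i-1},A_i\}$. This gives a forest $F$.
\item[-] Break the word before each root and each repetition. The pieces are paths of $F$, called \emph{sticks}. Let $\star_j$ be the last vertex of the stick that begins with the $j$-th repetition.
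\item[-] For $j=1,2,\dots$, add the edge $\{\star_{2j-1},\star_{2j}\}$ unless it creates a cycle.
\end{compactitem}
\end{algorithm}

\begin{theorem}\label{exact}
If all degrees are at least $2$, the output of Algorithm \ref{algD} has the law of the minimum spanning forest of $G^\D$.
\end{theorem}

The labels are not the weights. They are related to the graph through the following procedure, which is defined for every $\D$.

\subsection{The peeling}\label{peeling}
Orient the edges of $G^\D$ independently and uniformly. To \emph{retract} a leaf $x$, delete $x$ and its edge, and call the other endpoint $y$ the \emph{parent} of $x$. If $y$ has become a leaf, continue with $y$. If $y$ has become isolated, delete it and stop. Otherwise stop.

\begin{algorithm}\label{algP} \emph{Peeling of a weighted multigraph.}
\begin{compactitem}
\item[-] First phase: delete the isolated vertices. Retract the vertices with $d_v=1$ in the order of their indices, skipping those already deleted. What remains is the $2$-core.
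\item[-] Second phase: while the graph is not empty, cut its heaviest edge in the middle, which creates two \emph{artificial leaves}. Retract the one attached to the tail, then the other one if it is still there.
\end{compactitem}
\end{algorithm}

Let $R$ be the sum of $(\deg v-2)^+$ over the current graph. We denote its initial value by $R^+$ and its value on the $2$-core by $R^\circ$. It is even whenever there is no leaf. A half-edge is \emph{inner} if its vertex currently has degree at least $2$. When a leaf is deleted and its half-edge was matched with an inner half-edge, we say that the latter is \emph{drawn}.

\begin{proof}[Proof of Theorem \ref{exact}]
The first edge of a cycle to be touched cannot be pendant. So it is cut, and it is the heaviest edge of this cycle. Conversely, an edge which lies on a cycle of the current graph when it is cut is the heaviest edge of that cycle. Hence
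\begin{equation}\label{MSF}
\text{the minimum spanning forest consists of the edges never cut and of those that are bridges when cut.}
\end{equation}

Reveal the matching only as edges are deleted. Given what has been revealed, the remaining half-edges are matched uniformly and the weights of the uncut edges are in uniform order. The one exception is that the two leaves created by a cut are not matched together. Thus the tail of a cut edge is a uniform half-edge, and the partner of any other leaf is uniform among the remaining half-edges. In particular each draw is uniform among the inner half-edges. A vertex $v$ is drawn $d_v-1$ times, after which its last half-edge is no longer inner. We may therefore realize the draws by always taking the inner half-edge of largest label. The drawn vertices then spell the word of Algorithm \ref{algD} from right to left.

Reading a birth turns its vertex into a leaf, and the retraction continues. Reading a repetition ends the retraction and decreases $R$ by one. So $R$ is the number of unread repetitions. In the second phase, cuts occur when $R$ is even, say $R=2j$. Suppose that a birth has just been read during the first retraction after a cut, and that $x$ births and $y=2j$ repetitions are unread. There are $2x+y$ inner half-edges and one waiting artificial leaf. With probability $1/(2x+y+1)$ the next partner is that leaf, and we declare the birth a root. In this case a whole component, which was a cycle, has been removed, and $R$ is unchanged. Otherwise the parent is the preceding letter.

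If the first retraction ends with repetition $2j$, the second one meets no waiting leaf and ends with repetition $2j-1$. The cut edge is then $\{\star_{2j-1},\star_{2j}\}$. It follows that $F$ is the forest of the edges never cut, and that the other edges either close a stick into a cycle or are the $\{\star_{2j-1},\star_{2j}\}$, whose weights increase with $j$. By \eqref{MSF}, the minimum spanning forest contains $F$. So it is obtained by running Kruskal's algorithm from $F$, which is the last step of Algorithm \ref{algD}.
\end{proof}

We keep this coupling for every $\D$, with additional independent randomness in the first phase. At all times, given the past, the labels of the inner half-edges are in uniform order. Whenever there is no leaf, the current graph is conditionally a weighted configuration model.

For even $r\le R^\circ$, let $\C_r$ be the first graph without leaves in the peeling for which $R=r$. For $r>R^\circ$ let $\C_r$ be the $2$-core. Let $K_r$ be $\C_r$ without its \emph{cycle components}, that is, the components that are cycles. When viewed as a metric space, $K_r$ carries the distance of its minimum spanning forest. If $r<R^\circ$, this forest is read from Algorithm \ref{algD}. It is made of the sticks that begin with the first $r$ repetitions, of the sticks on which these are glued, and of the edges added for $j\le r/2$.

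\subsection{The $\Theta$-ICMST}
Let $\Omega_\Theta$ be the set of nonnegative sequences $\Theta=(\theta_i)_{i\ge0}$ with $\theta_1\ge\theta_2\ge\cdots$ and $\sum_{i\ge0}\theta_i^3=1$.

\begin{algorithm}\label{algT} \emph{Construction of the $\Theta$-ICMST.}
\begin{compactitem}
\item[-] For $i\ge1$ with $\theta_i>0$, let $X_i$ be independent Gamma variables with shape $2$ and rate $\theta_i$. Let
\[\mu(dz)=\theta_0^3\,z\,dz+\sum_{i\ge1}\theta_i\delta_{X_i}(dz).\]
\item[-] Let $(Y_j,Z_j)_{j\ge1}$, with $Y_1<Y_2<\cdots$, be a Poisson point process of intensity $dy\,\mu(dz)$ on $\{0<z<y\}$. Let $Y_0=0$.
\item[-] The \emph{roots} are the points of an independent Poisson point process of intensity $dy/y$ that fall in $\bigcup_{j\ge0}(Y_{2j},Y_{2j+1})$.
\item[-] Give $(0,\infty)$ the length measure $y\,dy$, and break it into closed sticks at the roots and at the $Y_j$. Glue the left end of the stick that starts at $Y_j$ to the point $Z_j$, and call its right end $\star_j$.
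\item[-] For $j=1,2,\dots$, identify $\star_{2j-1}$ with $\star_{2j}$ unless they are already connected.
\item[-] For even $r$, let $K_r^\Theta$ be the union of the sticks that start at $Y_1,\dots,Y_r$ and of the sticks that contain $Z_1,\dots,Z_r$. Let $\M^\Theta$ be the completion of $\bigcup_rK_r^\Theta$.
\end{compactitem}
\end{algorithm}
The measure $\mu$ is locally finite, since $\E\mu[0,u]\le u^2/2$. We check in Section \ref{first} that $\M^\Theta$ is almost surely connected, hence a real tree. Let $\q_k^\Theta$ be the uniform measure on $\star_1,\star_3,\dots,\star_{2k-1}$. When $\q^\Theta_k$ converges in probability for $d_P$, we call its limit $\p^\Theta$.

\section{Main results}\label{results}
For a degree sequence $\D$, let
\[S_j=\sum_v(d_v)_j,\qquad \s=S_3^{1/3},\qquad \lambda=\s^2/S_2 .\]
The first repetitions have labels of order $1/\s$, and the first sticks have length of order $1/\lambda$. For $t>0$ let
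\[\varphi(t)=\sum_{v:\,d_v\ge2}d_vt\,\min(d_vt,1),\qquad \psi(t)=\sum_{v:\,d_v\ge3}d_vt\,\min(d_vt,1)^2,\qquad b(t)=\frac{\varphi(t)}{\psi(t)}\ge1,\]
and for $t\le1$ let $b^*(t)=\max_{[t,1]}b$. Up to constants, $\varphi(t)$ and $\psi(t)$ are the mean numbers of letters and of repetitions with label at most $t$. So $b(t)$ is the typical length of a stick. The continuum analogues are
\[\psi^\Theta(u)=\theta_0^3u^3+\sum_{i\ge1}\theta_iu\,\min(\theta_iu,1)^2,\qquad b^\Theta(u)=u^2/\psi^\Theta(u).\]

Let $(\D_n)$ be degree sequences, let $M_n=M^{\D_n}$, and let $\p_n$ be deterministic probability measures on the vertices, for instance the uniform ones. Let $\bar\p_n$ be $\p_n$ conditioned on $M_n$.

\begin{Hypo}[$\D_n\ply\Theta$]\label{H1}
$\s_n\to\infty$, $\lambda_n\to0$, and $d^{\D_n}_i/\s_n\to\theta_i$ for every $i\ge1$.
\end{Hypo}
\begin{Hypo}[Supercriticality]\label{H2}
$R^\circ\to\infty$ in probability and $\max_v\p_n(v)\to0$. For some $c_0>0$, with probability tending to $1$, the components that are not trees have total $\p_n$-mass at least $c_0$.
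\end{Hypo}
If $\s_n\to\infty$ and $\lambda_n\to0$, then Assumption \ref{H1} holds along a subsequence. If moreover all degrees are at least $2$, Assumption \ref{H2} only asks that $\max_v\p_n(v)\to0$.

\subsection{Gromov--Prokhorov convergence}
\begin{Hypo}\label{H3}
$\displaystyle\lim_{u\to\infty}\limsup_{n\to\infty}\ \lambda_n\int_{u/\s_n}^1b_n(t)\,\frac{dt}t=0$.
\end{Hypo}
\begin{theorem}\label{GP}
Under Assumptions \ref{H1}, \ref{H2} and \ref{H3}, the measure $\p^\Theta$ exists, and $(\lambda_nM_n,\bar\p_n)$ converges weakly toward $(\M^\Theta,\p^\Theta)$ for the GP topology.
\end{theorem}

\subsection{Gromov--Hausdorff--Prokhorov convergence}
\begin{Hypo}\label{H4}
$\displaystyle\lim_{u\to\infty}\limsup_{n\to\infty}\ \lambda_n\int_{u/\s_n}^1b^*_n(t)\,\frac{dt}t=0$.
\end{Hypo}
\begin{theorem}\label{GHP}
Under Assumptions \ref{H1}, \ref{H2} and \ref{H4}, $\M^\Theta$ is almost surely compact, and
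\[(\lambda_nM_n,\bar\p_n)\longrightarrow(\M^\Theta,\p^\Theta)\quad\text{weakly for the GHP topology.}\]
\end{theorem}
The next result shows that the scaling, the limit and the condition are all forced.
\begin{theorem}\label{converse}
Assume that all degrees are at least $2$ and that $\s_n\to\infty$. Let $\e_n>0$ satisfy $\e_n\log\s_n\to0$. Suppose that $\e_nM_n$ converges weakly for the GH topology toward a compact space that is not almost surely a point. Then every subsequence has a further subsequence along which $\e_n/\lambda_n\to a\in(0,\infty)$ and Assumptions \ref{H1} and \ref{H4} hold. In particular the limit is $a\M^\Theta$.
\end{theorem}

\subsection{Geometry of the limits}
\begin{theorem}\label{geometry}
Let $\Theta\in\Omega_\Theta$.
\begin{compactitem}
\item[(a)] If $\int_1^\infty b^\Theta(u)\,du/u<\infty$, then $\p^\Theta$ exists.
\item[(b)] If $\int_1^\infty\sup_{x\ge u}b^\Theta(x)\,du/u<\infty$, then $\M^\Theta$ is almost surely compact. Otherwise it is almost surely unbounded.
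\item[(c)] If $\psi^\Theta(u)=u^{\alpha+o(1)}$ as $u\to\infty$, with $\alpha\in(2,3]$, then almost surely the Hausdorff and Minkowski dimensions of $\M^\Theta$ equal $\alpha/(\alpha-2)$.
\end{compactitem}
\end{theorem}

\subsection{Applications}
\begin{proposition}\label{simple}
If $\sum_vd_v^2=O(\sum_{v:d_v\ge2}d_v)$, then Theorems \ref{GP} and \ref{GHP}, with the same assumptions on $G^{\D_n}$, also hold for the MST of the uniform simple graph with degrees $\D_n$.
\end{proposition}

Let $\tau\in(3,4)$ and $\alpha=\tau-1$. We say that sequences $x_1\ge\dots\ge x_n\ge0$, which depend on $n$, \emph{follow a power law} if:
\begin{compactitem}
\item[(P1)] $n^{-1/\alpha}x_i\to c_i$ for every $i$, and $n^{-3/\alpha}\sum_ix_i^3\to\sum_ic_i^3=:\|\mathbf c\|^3<\infty$;
\item[(P2)] for some $a>0$ and all large $n$, $x_i\ge a(n/i)^{1/\alpha}$ for every $i\le an$;
\item[(P3)] the empirical distribution converges, with its second moment, toward the law of a variable $X$.
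\end{compactitem}
The multiplicative graph with weights $x$ has independent edges, with probabilities $1-\exp(-x_ix_j/\sum_lx_l)$.

\begin{corollary}\label{power}
Let $x$ follow a power law and let $\Theta=(0,c_1,c_2,\dots)/\|\mathbf c\|$. Consider either
\begin{compactitem}
\item[(i)] the configuration model or the uniform simple graph with degrees $x$, and let $m_2=\E[X(X-1)]$; or
\item[(ii)] the multiplicative graph with weights $x$, and let $m_2=\E[X^2]$.
\end{compactitem}
If $m_2>\E[X]$, the MST $M_n$ of the largest component, with its uniform measure, satisfies
\[n^{-\frac{\tau-3}{\tau-1}}M_n\longrightarrow\left(m_2\|\mathbf c\|^{-2}\M^\Theta,\p^\Theta\right)\quad\text{weakly for the GHP topology.}\]
The same holds for i.i.d.\ degrees or weights with $\proba(X>y)\sim\kappa y^{-\alpha}$, with $c_i=(\kappa/\Gamma_i)^{1/\alpha}$ for a unit Poisson process $(\Gamma_i)$. In that case, and whenever $c_i=i^{-1/\alpha+o(1)}$, the limit has Hausdorff dimension $(\tau-1)/(\tau-3)$.
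\end{corollary}
As usual, one of the i.i.d.\ degrees is increased by $1$ if their sum is odd.

\begin{corollary}\label{complete}
The scaling limit $\M$ of the MST of the complete graph is $(\M^\Theta,\p^\Theta)$ for $\Theta=(1,0,0,\dots)$.
\end{corollary}

\section{Study of the ancestral lines}\label{lines}
In this section $\D$ is fixed. For $x\ge1$,
\begin{equation}\label{scaling}
x\varphi(t)\le\varphi(xt)\le x^2\varphi(t),\qquad x\psi(t)\le\psi(xt)\le x^3\psi(t).
\end{equation}
We have $d^2\le2(d)_2$ for $d\ge2$ and $d^3\le\frac92(d)_3$ for $d\ge3$. Hence $d_1\le2\s$, and for $u\ge1$,
\begin{equation}\label{basic}
u/2\le\lambda\varphi(u/\s)\le2u^2,\qquad u/4\le\psi(u/\s)\le5u^3 .
\end{equation}
For $k>0$ define $t_k$ by $\psi(t_k)=k$. Then $t_k\le1$ for $k\le R^+$, and $(k/5)^{1/3}\le\s t_k\le4k$ for $k\ge5$.

\subsection{Stages and lines}
For $1\le k\le R^+$, \emph{stage $k$} is the part of the peeling during which $R=k$. Stages thus occur in decreasing order. Let $L_k$ be the number of inner half-edges at the start of stage $k$, and let $N_k$ be the number of those on vertices of degree at least $3$. Then $k\le N_k\le3k$, and the stage ends as soon as one of these $N_k$ half-edges is drawn.

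Let $\Lambda(t)$ and $R(t)$ be the numbers of letters and of repetitions with label at most $t$.
\begin{lemma}\label{counts}
For $t\le1$, the mean and the variance of $\Lambda(t)$ are at most $\varphi(t)$, those of $R(t)$ are at most $\psi(t)$, and $\E R(t)\ge c\psi(t)$. Moreover, for a suitable $C_0$, the event
\[\G_r=\{L_k\le C_0\,k\,b(t_k)\text{ for all }r\le k\le R^+\}\]
has probability at least $1-C/r$.
\end{lemma}
\begin{proof}
If $D_v(t)$ is the number of labels at most $t$ on $v$, then $\Lambda(t)=\sum_v(D_v(t)-1)^+$ and $R(t)=\sum_v(D_v(t)-2)^+$. Let $g_i(t)=\sum_vd_v\proba(\Bin(d_v-1,t)\ge i)$. The two means are $\int_0^tg_1$ and $\int_0^tg_2$. By the Efron--Stein inequality, the two variances are at most $tg_1(t)$ and $tg_2(t)$. The first claims follow, since $tg_1(t)\le\varphi(t)$ and $c\psi(t)\le tg_2(t)\le\psi(t)$.

Let $t=\min(1,C_1t_k)$ with $C_1$ large. If $t=1$ or $R(t)>k$, then $L_k\le2\Lambda(t)$. By Chebyshev's inequality and \eqref{scaling}, we get $L_k\le C\varphi(t_k)=Ckb(t_k)$ with probability at least $1-C/k$. Apply this to $k=r,2r,4r,\dots$ below $R^+$, and to $k=R^+$. The other $k$ follow since $L_k$ is increasing in $k$ and $\varphi(t_{2k})\le4\varphi(t_k)$.
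\end{proof}

The \emph{line} of a vertex or of an artificial leaf $x$ is the sequence formed by $x$, its parent, the parent of its parent, and so on. Its \emph{position} is its first element that is not yet deleted. A change of position is a \emph{step}. The line \emph{dies} if it reaches a waiting leaf. Let $T_r(x)$ be the number of its steps in the stages $k>r$.

For odd $j<R^\circ$, stage $j$ is the retraction of one artificial leaf $\star'_j$, whose parent is $\star_j$. A \emph{mark} is a deterministic vertex, or the leaf $\star'_j$ for a deterministic odd $j$.

\begin{lemma}\label{stage}
Condition on the peeling up to the start of stage $k$.
\begin{compactitem}
\item[(a)] At any time in the stage, the number of draws still to come in the stage is dominated by a geometric variable of mean $L_k/k$.
\item[(b)] A line whose position has degree at least $2$ moves during the stage with probability at most $2/k$.
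\item[(c)] Given that a line starts to move, its number of steps in the stage is dominated by the same geometric variable. In the second phase, it dies with conditional probability at most $1/k$. If it does not die, it ends the stage at the vertex of repetition $k$, which then has degree at least $2$.
\end{compactitem}
\end{lemma}
\begin{proof}
Each draw ends the stage with probability at least $N_k/L_k$, which gives (a). For the line to move in (b), its position must have degree $2$, and one of its two half-edges must be drawn before all the $N_k$ others. This has probability $2/(N_k+2)$. Each step of a moving line is a draw, except a step onto a waiting leaf, and after such a step the stage still contains a draw. So (a) bounds the number of steps. In the second phase at most one leaf is waiting, and it is met before the $N_k$ half-edges with probability $1/(N_k+1)$.
\end{proof}

\begin{lemma}\label{mean}
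For every mark $x$ and $1\le r<R^+$, $\displaystyle\ \E[T_r(x);\G_r]\le C\int_{t_r/2}^1b(t)\frac{dt}t$.
\end{lemma}
\begin{proof}
The value of $L_k$ is known at the start of stage $k$. So Lemma \ref{stage} bounds the expectation by $C\max_{k>r}b(t_k)+C\sum_{k>r}b(t_k)/k$, where the first term accounts for the first move of a leaf. By \eqref{scaling}, $b\asymp b(t_k)$ on $[t_k/2,t_k]$, this interval contains $t_{k-1}$, and $\log(t_k/t_{k-1})\ge1/(3k)$.
\end{proof}

\subsection{The cycle components}
The next lemma applies to any graph without leaves met in the peeling, conditionally on the past.
\begin{lemma}\label{cores}
Assume that all degrees are at least $2$, and let $2\le r\le R^+$ be even.
\begin{compactitem}
\item[(a)] $K_r$ is connected with probability at least $1-Cr^{-2/3}$.
\item[(b)] Given the peeling up to $\C_r$, a vertex of $\C_r$ lies on a cycle component with probability at most $1/r$. Two distinct vertices lie on the same cycle component with probability at most $2/r^2$.
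\item[(c)] The line of a given vertex meets $K_r$ with probability at least $1-3/r$.
\end{compactitem}
\end{lemma}
\begin{proof}
Suppressing a given set of vertices of degree $2$ in a configuration model leaves a configuration model, by symmetry. Let $N=2m\ge r$ be the number of half-edges of $\C_r$ on vertices of degree at least $3$.

For (a), suppress all the vertices of degree $2$. At most $2m/3$ vertices remain. If the graph is disconnected, some set of vertices of total degree $2j$, with $2\le j\le m/2$, is matched to itself. Let $y=j/(m-j)\le1$ and $Q_j=y^{-j}(1+y)^m\ge(m/j)^j$. The number of sets of total degree $2j$ is at most
\[y^{-2j/3}\prod_v(1+y^{\deg(v)/3})\le Q_j^{2/3}.\]
Each is matched to itself with probability $\binom mj/\binom{2m}{2j}\le1/\binom mj\le\sqrt{8j}/Q_j$. Finally $\sum_{j=2}^{m/2}\sqrt{8j}\,(j/m)^{j/3}\le Cm^{-2/3}$.

For (b), only vertices of degree $2$ matter. Suppress all the other vertices of degree $2$. The two probabilities are then $1/(N+1)$ and $2/((N+1)(N+3))$.

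For (c), by Lemma \ref{stage} the line dies before $\C_r$ with probability at most $\sum_{k>r}2/k^2\le2/r$. If it survives, apply (b) to its position.
\end{proof}

\subsection{Distance to the first sticks}
For even $r\ge4$ let $r_i=r^{2^i}$ and
\[H_r=\sum_{i\ge0:\ r_i<R^+}b^*(t_{r_i})\log r_i .\]
By \eqref{scaling}, $t_{r_i}/t_{\sqrt{r_i}}\ge r_i^{1/6}$. Since $b^*$ is nonincreasing, for $r<R^+$,
\begin{equation}\label{Hint}
H_r\le6\int_{t_{\sqrt r}}^1b^*(t)\frac{dt}t .
\end{equation}

\begin{proposition}\label{height}
With probability at least $1-C/\log r-\proba(R^\circ\le r)$, the graph $K_r$ is connected and contained in the main component, and
\[\max_xT_r(x)\le CH_r,\qquad d_H(K_r,M^\D)\le CH_r .\]
\end{proposition}
\begin{proof}
We work on the event that $R^\circ>r$, that $\G_r$ holds and that $K_r$ is connected. Let $B_i=b^*(t_{r_i})\log r_i$.

\emph{Step 1: the lines.} Let $h_i$ be the largest number of steps made by a line in the stages $r_i<k\le r_{i+1}$. Let $q=1/(C_0b^*(t_{r_i}))$. A geometric variable $\xi$ of mean at most $1/q$ satisfies $\E e^{q\xi/2}\le2$. Fix $k$ in this range, and let $\xi_k$ be the number of steps made in the stages $r_i<l<k$ by the line of the vertex of repetition $k$. By Lemma \ref{stage}, applied stage after stage,
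\[\E[e^{q\xi_k/2};\G_r]\le\prod_{r_i<l\le r_i^2}(1+2/l)\le r_i^2 .\]
So on $\G_r$ we have $\xi_k\le10q^{-1}\log r_i$ outside an event of probability $r_i^{-3}$. The same holds for the number of draws in stage $k$. A line whose first move in the range occurs in stage $k$ either dies or joins the line of the vertex of repetition $k$. A union bound over $k$ gives $h_i\le CB_i$ outside an event of probability $C/r_i$.

\emph{Step 2: the cycles.} For $r_i<R^\circ$, let $\ell_i$ be the number of vertices on cycle components of $\C_{r_i}$. By Lemma \ref{cores}(b) its conditional mean is at most $L_{r_i}/r_i$. So $\ell_i\le B_i$ outside an event of probability $C/\log r_i$.

\emph{Step 3: the bridges.} Let $k$ be even with $r_i\le k<\min(r_{i+1},R^\circ)$. Let $e_k$ be the last edge cut before $\C_k$, and let $x_k,y_k$ be the positions in $\C_k$ of the lines of its two artificial leaves. Call $k$ \emph{bad} if one of $x_k,y_k$ lies on a cycle component of $\C_k$ and the line of the other does not meet $K_{r_i}$.

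Suppose that $x_k=y_k$ has degree $2$ in $\C_k$. Then at the start of stage $k+1$, the vertex of repetition $k+2$ had degree $2$ or $3$, and it was drawn in that stage. This has probability at most $5/k$. So by Lemma \ref{cores}(b), $x_k$ and $y_k$ lie on the same cycle component with probability at most $7/k^2$.

Otherwise, condition on the cycle component $\Gamma$ that contains one of them. The graph $\C_k\setminus\Gamma$ is a weighted configuration model, and removing $\Gamma$ changes neither the lines of its vertices nor $K_{r_i}$. By Lemma \ref{cores}(b,c),
\[\proba(k\text{ is bad})\le\frac7{k^2}+2\cdot\frac1k\cdot\frac3{r_i}\le\frac{13}{kr_i}.\]
So no $k$ in this range is bad, outside an event of probability $C(\log r_i)/r_i$.

\emph{Step 4: conclusion.} The failure probabilities sum to at most $C/\log r$. Assume that none of the failures occurs. Let $r_i<R^\circ$ and $v\in K_{r_{i+1}}$. If the line of $v$ meets $K_{r_i}$, it does so in at most $h_i$ steps.

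Otherwise, in at most $h_i$ steps, it reaches a cycle $\Gamma$ which is either a component of $\C_{r_i}$ or is removed as a component before $\C_{r_i}$. In both cases $|\Gamma|\le h_i+\ell_i$, and only one edge of $\Gamma$ is cut. Since $v\in K_{r_{i+1}}$, the cycle $\Gamma$ is not a component of $\C_{r_{i+1}}$. Removing a cycle component does not affect the other components. So $\Gamma$ first appears as a component in some $\C_k$ with $k$ as in Step 3, and it contains $x_k$ or $y_k$, say $x_k$. As $k$ is not bad, the line of $y_k$ meets $K_{r_i}$. Hence $y_k\notin\Gamma$, and $e_k$ was a bridge when it was cut. By \eqref{MSF} it belongs to the minimum spanning forest. In this forest we can now go from $v$ to $\Gamma$, along $\Gamma$, up to $e_k$, across $e_k$, and down to $K_{r_i}$.

Thus every vertex of $K_{r_{i+1}}$ is within distance $4h_i+\ell_i+1\le CB_i$ of $K_{r_i}$. In particular $K_{R^\circ}$ is connected, so it lies in the only component of surplus at least $2$. The other vertices of this component reach $K_{R^\circ}$ along their lines in stages larger than $R^\circ$, hence in at most $\sum_ih_i$ steps. Summing over $i$ ends the proof.
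\end{proof}

\subsection{Where the lines enter}
Let $r$ be even, and work on the event $r<R^\circ$. A half-edge of $G^\D$ is \emph{free} if its vertex is in $\C_r$ but its edge is not. A line which starts outside $\C_r$ and reaches $\C_r$ enters it through a free half-edge.

\begin{lemma}\label{entrance}
\begin{compactitem}
\item[(a)] Given $\C_r$ with its weights and orientations, the joint law of the entrance half-edges and of the numbers $T_r(x)$, over all marks $x$, is invariant under permutations of the free half-edges.
\item[(b)] Let $x\ne x'$ be marks and $T>0$. Let $E$ be the event that both lines enter $\C_r$ through the same half-edge, each in at most $T$ steps. Then $\E[|\C_r|;E]\le2T$.
\end{compactitem}
\end{lemma}
\begin{proof}
For (a), plug the edges into the free half-edges according to a permutation, keeping weights and orientations. Until $\C_r$ is reached, any retraction that arrives at a vertex of $\C_r$ stops there. So the two graphs are peeled in the same way and have the same $\C_r$. This operation is a bijection and preserves the law of the weighted graph.

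For (b), on $E$ the first common vertex $w$ of the two lines is outside $\C_r$. The line that arrives last at $w$ does so in one of its first $T$ steps, while $w$ is the position of the other line and has some degree $D\ge2$. There are at most $2T$ such steps to consider. Condition on the past just before one of them, and let $L$ be the number of inner half-edges. The step lands on $w$ with probability at most $D/L$.

Suppose that it does, and that $w\notin\C_r$. Then every vertex of $\C_r$ has two labels smaller than the birth label of $w$. An inner half-edge of another vertex has such a label with conditional probability $2/D$. Indeed, for $D\ge3$ it must be one of the two smallest among itself and the $D-1$ remaining half-edges of $w$, and for $D=2$ the claim is trivial. So the conditional mean of $|\C_r|\mathbf 1_{w\notin\C_r}$ is at most $L/D$, and each step contributes at most $1$.
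\end{proof}

\section{A lower bound}\label{lowersec}
\begin{proposition}\label{lower}
Assume that all degrees are at least $2$. Let $j\ge1$, $u\ge2$ and $u/\s\le t^+\le1/2$, and let $\bar b(t)=\max_{[t,t^+]}b$. With probability at least $1-Cju^{-c}$, the union of the sticks that begin with a repetition of label at most $2t^+$ contains $j$ disjoint paths, each with at least
\[c\int_{u/\s}^{t^+}\bar b(t)\frac{dt}t-C\log(\s t^+)\]
vertices.
\end{proposition}
\begin{proof}
We may assume that $u$ is large and that $j\le cu^{1/4}$.

\emph{Step 1: choice of the scales.} Split $[u/\s,t^+]$ into the blocks $u^{2^l}\le\s t<u^{2^{l+1}}$. In each block that meets the closed set $\{b=\bar b\}$, select the smallest point of this set. On any block, $\bar b$ is at most the value of $b$ at the first point selected in this block or later. Hence $\int\bar b\,dt/t\le2\sum b(s)\log(\s s)$, where the sum is over the selected points.

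Keep the blocks of the parity that contributes most, and discard the points with $b(s)<B$, where $B\ge8$ is a constant fixed below. We obtain $s_1<\dots<s_m$ such that, with $u_i=\s s_i$,
\begin{equation}\label{scales}
u_{i+1}\ge u_i^2,\qquad b(s_i)\ge B,\qquad\sum_ib(s_i)\log u_i\ge\frac14\int_{u/\s}^{t^+}\bar b(t)\frac{dt}t-2B\log(\s t^+).
\end{equation}

Let $s=s_i$. The vertices with $d_v>1/s$ contribute equally to $\varphi(s)$ and $\psi(s)$. As $b(s)\ge8$, the other vertices contribute at least half of $\varphi(s)$.

Now let $i<m$, so that $4s\le t^+$ and $b(4s)\le b(s)$. The vertices with $d_vs>1/4$ contribute at most $4\psi(s)\le\varphi(s)/2$ to $\varphi(s)$. Therefore $\varphi(4s)\ge8\varphi(s)$, and so $\psi(4s)\ge8\psi(s)$. On the other hand $\psi(4s)\le4\psi(s)+64\sum_{3\le d_v\le1/s}(d_vs)^3$. Hence
\begin{equation}\label{smallmass}
\sum_{3\le d_v\le1/s}(d_vs)^3\ge\psi(s)/16\qquad(i<m).
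\end{equation}

\emph{Step 2: one scale.} Let $s=s_i$ and $U=u_i$, and recall that $\psi(s)\ge U/4$. In this step every claim holds outside an event of probability $CU^{-c}$.

An \emph{obstacle} is a label in $[s,2s]$ on a vertex that has at least three labels below $2s$. Every repetition in $[s,2s]$ is an obstacle. A vertex is \emph{plain} if $d_v\le1/s$ and it has exactly one label below $s$ and exactly one in $[s,2s]$. For $2\le d_v\le1/s$ this has probability at least $c(d_vs)^2$. By Lemma \ref{counts}, Step 1 and Chebyshev's inequality:
\begin{compactitem}
\item[-] the number $N$ of obstacles is at most $3R(2s)\le C\psi(s)$;
\item[-] there are at least $c\varphi(s)$ births before $s$, and at most $C\varphi(s)$ before $2s$;
\item[-] there are at least $c\varphi(s)$ plain vertices, and if $i<m$ then $\sum_{v\text{ plain}}(d_v-2)s\ge c\psi(s)$.
\end{compactitem}
Condition on the labels and roots below $s$, and on the set of half-edges with label in $[s,2s]$. The labels of these half-edges are i.i.d.\ uniform on $[s,2s]$. Suppose that we are given at least $U^{3/4}/2$ of them, called \emph{seeds}, which are determined by the conditioning and lie on vertices born before $s$.

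Let $\delta=c_1s\log U/\psi(s)$. A seed of label $y$ is \emph{clear} if $(y,y+2\delta]$ is contained in $[s,2s]$ and contains no obstacle. This has probability $q=(1-2\delta/s)^N$, and $q\ge U^{-1/8}$ if the constant $c_1$ is small. Two clear seeds have disjoint intervals, so two seeds are both clear with probability at most
\[(1-4\delta/s)^{N-2}\le q^2(1+CU^{-1}\log U).\]
By Chebyshev's inequality at least $U^{5/8}/4$ seeds are clear. Keep the first $\lceil U^{5/8}/4\rceil$ of them, and condition on the obstacles.

All the letters in the kept intervals are births. Their mean number is at most $C\varphi(s)U^{5/8}\delta/s$, and each is a root with probability at most $C/\varphi(s)$. Since $U^{5/8}\delta/s\le CU^{-3/8}\log U$, there is no root in the kept intervals. The births in such an interval thus form a path attached to the vertex of the seed.

The birth labels of the plain vertices are still i.i.d.\ uniform. The number of them in a lower half $(y,y+\delta]$ is binomial with mean at least $c\,b(s)\log U$, where $c$ does not depend on $B$. For $B$ large, Chernoff's bound shows that every kept lower half contains at least half as many.

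If $i<m$, consider the sum of $(d_v-2)s$ over the plain vertices born in the kept upper halves $(y+\delta,y+2\delta]$. Its terms are independent and at most $1$, and its mean is at least $c\psi(s)U^{5/8}\delta/s\ge cU^{5/8}$. So it exceeds $U^{1/2}$. In other words, these vertices carry at least $\s U^{-1/2}$ half-edges with label above $2s$.

\emph{Step 3: induction.} Among these half-edges, take as seeds for the scale $s_{i+1}$ those whose label falls in $[s_{i+1},2s_{i+1}]$. Their number is conditionally binomial, with mean at least $u_{i+1}u_i^{-1/2}\ge u_{i+1}^{3/4}$. So Step 2 can be repeated.

To start, split the half-edges of each vertex of degree at least $3$ into groups of sizes between $\min(d_v,2/s_1)$ and $5/s_1$. A group of size $g$ has at least two labels below $s_1$ and one in $[s_1,2s_1]$ with probability at least $c(gs_1)^3$, independently of the other groups. So, with probability at least $1-C/u_1$, there are $c\psi(s_1)\ge cu_1$ possible seeds. Share them into $j$ families and run the induction for each family.

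The total probability of failure is at most $Cj\sum_iu_i^{-c}\le Cju^{-c}$. Each family yields a path that crosses one lower half at every scale. Different families use disjoint intervals, and \eqref{scales} gives the length.
\end{proof}

\section{Proof of the main theorems}\label{proofs}
\subsection{Convergence of the first sticks}\label{first}
\begin{lemma}\label{sticks}
Assume that $\D_n\ply\Theta$ and that $R^\circ\to\infty$ in probability. There is a coupling under which, almost surely, the following holds for every even $r$. For large $n$, the sticks of $K_r$ and $K_r^\Theta$ are glued and joined in the same pattern. The lengths of the sticks of $K_r$ and the positions of the gluing points, multiplied by $\lambda_n$, converge toward those of $K_r^\Theta$. Moreover $\lambda_n|\C_r|\to Y_{r+1}^2/2$.
\end{lemma}
\begin{proof}
Multiply the labels by $\s$. To each repetition associate the point $(y,z)$, where $y$ is its label and $z$ is the birth label of its vertex. Different vertices contribute independently.

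The labels of a fixed vertex $i$ converge toward a Poisson process of rate $\theta_i$. Its second point has the law of $X_i$, and the later points give the part of $(Y_j,Z_j)$ that comes from the atom $\theta_i\delta_{X_i}$. Choose $m_n\to\infty$ so slowly that the joint contribution of the first $m_n$ vertices converges toward the contribution of all the atoms, and that $\s^{-3}\sum_{v>m_n}(d_v)_3\to\theta_0^3$. Then $d_{m_n+1}/\s\to0$.

The probability that some $v>m_n$ has four labels below $u$ is at most $u^4d_{m_n+1}/\s\to0$. The third and second labels of $v$ have joint density $(d_v)_3\s^{-3}z(1-y/\s)^{d_v-3}$. So these vertices contribute in the limit an independent Poisson point process of intensity $\theta_0^3z\,dz\,dy$. Altogether the points converge toward $(Y_j,Z_j)_{j\ge1}$.

The number of births below $u$ is a sum of independent indicators, with mean $S_2u^2/(2\s^2)+O(u^3)$. Multiplied by $\lambda$, it converges in probability toward $u^2/2$, uniformly on compact sets. Toss the coin of Algorithm \ref{algD} for every birth, whatever the parity. The sum of the success probabilities over an interval $[u,u']\subset(0,\infty)$ converges toward $\log(u'/u)$. So the successes converge toward an independent Poisson point process of intensity $dy/y$.

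Almost surely, no $Z_j$ is a root or one of the $Y_i$, and no root is one of the $Y_i$. The lemma follows from Skorokhod's representation theorem and the description of $K_r$ in Section \ref{peeling}.
\end{proof}

Every $\Theta$ is the limit of a \emph{model sequence} $\D_n$, defined as follows. Take one vertex of degree $\lfloor n\theta_i\rfloor$ for each $i\ge1$ with $n\theta_i\ge3$. Add
\[\Big\lceil\frac{n^3}6\Big(\theta_0^3+\sum_{i\ge1:\,n\theta_i<3}\theta_i^3\Big)\Big\rceil\]
vertices of degree $3$, and one more if parity requires it. Finally add $n^3$ vertices of degree $2$. Then $\s_n\sim n$ and $\D_n\ply\Theta$, and Assumption \ref{H2} holds for the uniform measure. Comparing the sums term by term and using \eqref{basic}, we get for large $n$
\begin{equation}\label{model}
\psi_n(u/\s_n)\asymp\psi^\Theta(u)\quad\text{and}\quad\lambda_nb_n(u/\s_n)\le Cb^\Theta(u),\qquad1\le u\le\s_n .
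\end{equation}
For bounded $u$, the vertices with $d_v>\s/u$ contribute $O(\s^2)=o(S_2)$ to $S_2$. So on compact subsets of $[1,\infty)$ we also have $\lambda_nb_n(u/\s_n)\ge cb^\Theta(u)$ for large $n$.

By Lemmas \ref{cores}(a) and \ref{sticks} for the model sequence, $K_r^\Theta$ is connected with probability at least $1-Cr^{-2/3}$. Hence $\M^\Theta$ is almost surely connected.

\subsection{Proof of Theorem \ref{GP}}
Let $\q_{n,k}$ be the uniform measure on $\star_1,\star_3,\dots,\star_{2k-1}$. We claim that, in $\lambda_nM_n$,
\begin{equation}\label{claim}
\lim_{k\to\infty}\limsup_{n\to\infty}\proba\big(d_P(\bar\p_n,\q_{n,k})>\e\big)=0\qquad\text{for every }\e>0 .
\end{equation}
This is enough. Indeed, for large $r$, with probability close to one $K_r$ is connected and is a subtree of $M_n$. So Lemma \ref{sticks} shows that $(\lambda_nM_n,\q_{n,k})$ converges toward $(\M^\Theta,\q_k^\Theta)$ for the GP topology, and that $d_P(\q_{n,k},\q_{n,k'})$ converges weakly toward $d_P(\q^\Theta_k,\q^\Theta_{k'})$. By \eqref{claim}, $(\q_k^\Theta)$ is Cauchy in probability, so $\p^\Theta$ exists. The principle of Section \ref{topo} concludes.

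We now prove \eqref{claim}. Fix a small $\delta>0$, and let $\Delta=\delta/\lambda$ and $T=\delta^4\Delta$. By Lemmas \ref{counts}, \ref{mean}, \ref{cores} and \ref{sticks}, Proposition \ref{height} and Assumption \ref{H3}, we can fix an even $r$ such that for large $n$:
\begin{compactitem}
\item[-] with probability at least $1-\delta^2$, $r<R^\circ$, $K_r$ is a subtree of $M_n$, and $|\C_r|\ge\Delta$;
\item[-] for every vertex $x$, and every $x=\star'_j$ with $j>r$, the following has probability at most $\delta^2$: either $T_r(x)>T$, or $x$ is not in a tree component and its line misses $K_r$.
\end{compactitem}
We work on the first event. Let $\nu$ be either $\p_n$ or the uniform measure on $\star'_1,\star'_3,\dots,\star'_{2k-1}$. Below, $o(1)$ refers to the limit $n\to\infty$ and then $k\to\infty$.

The leaves $\star'_j$ with $j<r$ have mass $o(1)$. We also have $\E\p_n(\C_r)=o(1)$. Indeed, for large $u$, with probability close to one all the vertices of $\C_r$ are born before $u/\s$. A vertex is born before $u/\s$ with probability at most $(d_vu/\s)^2$. For each $\eta>0$ the number of vertices with $d_v>\eta\s$ is bounded, and $\max\p_n\to0$.

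For a free half-edge $h$, let $w_h$ be the $\nu$-mass of the marks whose line enters $\C_r$ through $h$ in at most $T$ steps. Let $W=\sum_hw_h$, and let $\pi$ be the uniform probability on the free half-edges.

Take a maximal set of vertices of $K_r$ at mutual distances larger than $2\Delta$. It has at most $\max(1,|K_r|/\Delta)$ elements, and they are the centres of a partition of $K_r$ into cells of radius at most $2\Delta$. Add the cell $\C_r\setminus K_r$. There are at most $2|\C_r|/\Delta$ cells. For a cell $Q$, write $w(Q)$ and $\pi(Q)$ for the masses of its free half-edges.

Condition on $\C_r$ and on the multiset of the $w_h$. By Lemma \ref{entrance}(a), $w(Q)$ is the sum of a sample without replacement. So its mean is $W\pi(Q)$ and its variance is at most $\pi(Q)\sum_hw_h^2$. By the Cauchy--Schwarz inequality, the conditional mean of $\sum_Q|w(Q)-W\pi(Q)|$ is at most
\[\Big(\frac{2|\C_r|}\Delta\sum_hw_h^2\Big)^{1/2}.\]
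Expand $\sum_hw_h^2$ as a sum over pairs of marks. The diagonal is at most $\max\nu=o(1)$, and $|\C_r|/\Delta$ is tight. Lemma \ref{entrance}(b) bounds the other terms. Therefore
\[\E\min\Big(1,\sum_Q|w(Q)-W\pi(Q)|\Big)\le(4T/\Delta)^{1/2}+o(1)=2\delta^2+o(1).\]

So, with probability at least $1-C\delta-o(1)$, two things hold. First, $\sum_Q|w(Q)-W\pi(Q)|\le\delta$. Second, the marks that are neither in a tree component nor counted in a cell of $K_r$ have mass at most $\delta$. In particular $|W-\nu(M_n)|\le\delta$ and $\nu(M_n)\ge c_0-\delta$. Each counted mark is within distance $T+2\Delta\le3\delta/\lambda$ of the centre of its cell. Hence both $\bar\p_n$ and $\q_{n,k}$ are within Prokhorov distance $C\delta/c_0$ of the measure that gives mass $\pi(Q)$ to the centre of each cell $Q$ of $K_r$. This measure does not depend on $\nu$, and \eqref{claim} follows. \qed

\subsection{Proofs of Theorems \ref{GHP} and \ref{converse}}
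\begin{proof}[Proof of Theorem \ref{GHP}]
By Proposition \ref{height}, \eqref{Hint} and Assumption \ref{H4}, for every $\e>0$,
\begin{equation}\label{leaftight}
\lim_{r\to\infty}\limsup_{n\to\infty}\proba\big(\lambda_nd_H(K_r,M_n)>\e\big)=0 .
\end{equation}
By Lemma \ref{sticks}, it follows that $\sup_{r'>r}d_H(K_r^\Theta,K_{r'}^\Theta)\to0$ in probability. So $\M^\Theta$ is almost surely compact. Assumption \ref{H4} implies Assumption \ref{H3}, so $\p^\Theta$ exists and \eqref{claim} holds. We conclude by the principle of Section \ref{topo}, approximating $(M_n,\bar\p_n)$ by its subspace $(K_{2k},\q_{n,k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Here $R^\circ=R^+\to\infty$. We first show that
\begin{equation}\label{necessary}
\lim_{u\to\infty}\limsup_{n\to\infty}\ \e_n\int_{u/\s_n}^1b_n^*(t)\frac{dt}t=0 .
\end{equation}
Suppose that this limit exceeds some $\eta>0$. Apply Proposition \ref{lower} with $t^+=1/2$. By \eqref{scaling}, the integral there is at least a quarter of the integral above for large $n$. By Lemma \ref{cores}(a) the paths lie in $M_n$ with probability tending to $1$. Since $\e_n\log\s_n\to0$, for every $j$ there are infinitely many $n$ such that, with probability at least $1/2$, $\e_nM_n$ contains $j$ disjoint paths of length $c\eta$.

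Root the tree. Each path contains a descending path of half its length. The bottom ends of disjoint descending paths of length $\ell$ are at mutual distance at least $\ell$. So there are $j$ points at mutual distance at least $c\eta/2$. As $j$ is arbitrary, this contradicts GH tightness, and \eqref{necessary} holds.

By \eqref{basic}, $b(u/\s)\ge1/(10u^2\lambda)$, so \eqref{necessary} shows that $\e_n/\lambda_n$ is bounded. Suppose that it tends to $0$ along a subsequence. On $\G_r$ we have $|K_r|\le L_r\le C\varphi(t_r)\le Cr^2/\lambda$. Together with Proposition \ref{height}, \eqref{Hint} and \eqref{necessary}, this makes the diameter of $\e_nM_n$ tend to $0$ in probability, which is excluded.

Hence $\lambda_n\asymp\e_n\to0$, and \eqref{necessary} is Assumption \ref{H4}. A diagonal extraction gives Assumption \ref{H1} and the convergence of $\e_n/\lambda_n$. Theorem \ref{GHP} identifies the limit.
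\end{proof}

\subsection{Proof of Theorem \ref{geometry}}
We use the model sequence of $\Theta$, with the uniform measure $\p_n$.

\begin{proof}[Proof of (a) and (b)]
By \eqref{model}, the convergence of the first integral implies Assumption \ref{H3}, and that of the second implies Assumption \ref{H4}. This gives (a) and the first half of (b).

Now assume that the second integral diverges. Apply Proposition \ref{lower} with $j=1$ and $t^+=u'/\s_n$, for fixed $u<u'$. The path lies in $K_r$ as soon as $r\ge R(2t^+)$, and $R(2t^+)$ is tight. By Lemma \ref{sticks}, with probability at least $1-Cu^{-c}$ the diameter of $\M^\Theta$ is at least $c\int_u^{u'}\max_{[x,u']}b^\Theta\,dx/x$. Let $u'\to\infty$, then $u\to\infty$.
\end{proof}

\begin{proof}[Proof of (c)]
Let $\gamma=1-2/\alpha$ and fix a small $\e>0$. An event depending on an even $r$ is \emph{likely} if its complement has probability $O(1/\log r)$. For discrete events we take the $\limsup$ in $n$ first.

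The variable $\mu[0,u]$ has mean $\asymp\psi^\Theta(u)/u$, and its variance is at most its mean. Given $\mu$, the number of $Y_j\le u$ is Poisson with mean $\int_0^u\mu[0,y]\,dy$. So for any fixed $\eta>0$, outside events of polynomially small probability,
\begin{equation}\label{poly}
u^{\alpha-1-\eta}\le\mu[0,u]\le u^{\alpha-1+\eta},\qquad r^{1/\alpha-\eta}\le Y_r\le r^{1/\alpha+\eta}.
\end{equation}
By \eqref{model}, $\lambda H_r\le r^{-\gamma+o(1)}$ uniformly in large $n$. So by Lemma \ref{sticks} and Proposition \ref{height} it is likely that $K_r$ is connected and that
\begin{equation}\label{likely}
r^{1-\gamma-\e}\le\lambda|\C_r|\le r^{1-\gamma+\e},\qquad\lambda\max_xT_r(x)\le r^{-\gamma+\e},\qquad\lambda d_H(K_r,M_n)\le r^{-\gamma+\e}.
\end{equation}

\emph{Upper bound.} Passing to the limit, it is likely that $K_r^\Theta$ is a tree of length at most $r^{1-\gamma+\e}$ which is $r^{-\gamma+\e}$-dense in $\M^\Theta$. Then $\M^\Theta$ is covered by $r$ balls of radius $3r^{-\gamma+\e}$. By the Borel--Cantelli lemma, this eventually holds along even integers $r\sim\exp((1+\e)^i)$. Letting $\e\to0$, the upper Minkowski dimension is at most $1/\gamma$.

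\emph{Lower bound.} Let $x$ be a uniform vertex. By Lemma \ref{cores}(c), it is likely that its line enters $K_r$, through some half-edge $h$, and that the vertices whose line misses $K_r$ have mass at most $r^{-1+\e}$. By Lemma \ref{entrance}(b) with $T=r^{-\gamma+\e}/\lambda$, \eqref{likely} and Markov's inequality, it is likely that the vertices whose line enters through $h$ have mass at most $r^{-1+3\e}$. Every vertex closer to $x$ than $d(x,K_r)$ is of one of these two kinds.

Next we show that $\lambda d(x,K_r)\ge r^{-\gamma-3\e}$ is likely. Let $\rho\sim r^{1+\e}$ be even. By Lemma \ref{entrance}(a), given $\C_\rho$, the lines of $x$ and of $\star'_{\rho+1}$ enter $\C_\rho$, when they do, through uniform free half-edges. The second line always does. So the probability that the line of $x$ enters $\C_\rho$ at a vertex of $\C_r$ is at most the probability that the vertex of repetition $\rho+1$ lies in $\C_r$. The latter tends to $\E[\mu[0,Y_{r+1}]/\mu[0,Y_{\rho+1}]]$, which is polynomially small by \eqref{poly}.

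It is therefore likely that the line of $x$ moves in some stage $r<k\le\rho$. Consider its first such move. Each step ends the move with conditional probability at most $(3\rho+1)/L$, where $L\ge|\C_r|$ is the current number of inner half-edges. So the probability that \eqref{likely} holds and that the move has fewer than $r^{-\gamma-3\e}/\lambda$ steps is $O(r^{-\e})$.

Thus it is likely that the open ball of radius $r^{-\gamma-3\e}$ around $x$ in $\lambda M_n$ has $\bar\p_n$-mass at most $3r^{-1+3\e}$. The mass of an open ball is lower semicontinuous. So, by Theorem \ref{GHP}, the same event is likely in $\M^\Theta$ for $x$ sampled from $\p^\Theta$. Apply the Borel--Cantelli lemma along the same sequence and let $\e\to0$. Almost surely, for $\p^\Theta$-almost every $x$,
\[\liminf_{\delta\to0}\frac{\log\p^\Theta(B(x,\delta))}{\log\delta}\ge\frac1\gamma .\]
By the mass distribution principle, the Hausdorff dimension is at least $1/\gamma=\alpha/(\alpha-2)$.
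\end{proof}

\section{Simple graphs, power laws and multiplicative graphs}\label{models}
\subsection{Proof of Proposition \ref{simple}}
Let $\mathcal S$ be the event that $G^{\D_n}$ is simple. Given $\mathcal S$ the graph is uniform. By \cite{Janson}, $\liminf\proba(\mathcal S)>0$ whenever $\sum d_v\to\infty$ and $\sum d_v^2=O(\sum d_v)$. So \eqref{claim} and \eqref{leaftight} remain true given $\mathcal S$. It is enough to show that, for each $r$, the limit of $K_r$ in Lemma \ref{sticks} is unchanged by the conditioning. Since $b\ge1$, Assumption \ref{H3} gives $\lambda\log\s\to0$.

Fix an even $\rho$. We claim that, with probability tending to $1$:
\begin{compactitem}
\item[(i)] $K_\rho$ has no loop and no multiple edge;
\item[(ii)] the number of vertices on cycle components of $\C_\rho$ exceeds any given constant;
\item[(iii)] no edge outside $\C_\rho$ joins two distinct vertices of $\C_\rho$.
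\end{compactitem}
Every cycle of $K_\rho$ contains a cut edge, hence the right end of a stick. In the limit no gluing point is at such an end, so the cycle is long. This gives (i). In the limit the roots accumulate at $0$, which gives (ii).

An edge as in (iii) is cut, and yields two consecutive letters that are repetitions of distinct vertices $v,v'$ of $\C_\rho$. For large $u$, with probability close to one, the vertices of $\C_\rho$ are born before $u/\s$ and all repetitions have labels above $1/(u\s)$. Group the half-edges of each vertex other than $v,v'$ in disjoint pairs. By the assumption on the degrees there are at least $cS_2$ pairs. The larger label of a pair is a letter, so it cannot fall between two consecutive letters. The mean number of such pairs of repetitions is therefore at most
\[\Big(\sum_v(d_v)_3\frac{u^2}{\s^2}\Big)^2\iint_{1/(u\s)<t<t'<1}e^{-cS_2(t'^2-t^2)}\,dt\,dt'\le Cu^4\lambda\log(u\s)\longrightarrow0 .\]
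This proves (iii).

Now let $\rho=\rho_n\to\infty$ so slowly that (i)--(iii) and $\rho<R^\circ$ still hold with probability tending to $1$. Up to an event of vanishing probability, $\mathcal S=\mathcal S'\cap\mathcal S''$. Here $\mathcal S'$ says that the edges outside $\C_\rho$ form a simple graph, and $\mathcal S''$ says that the cycle components of $\C_\rho$ are simple.

The event $\mathcal S'$ is determined by the peeling up to $\C_\rho$. Condition on this peeling and on the weighted graph $K_\rho$, which determines $K_r$. The cycle components form a $2$-regular configuration model on a diverging number of vertices. So $\mathcal S''$ has conditional probability tending to $e^{-3/4}$ \cite{Bollobas}. It remains to show that, given the peeling up to $\C_\rho$, the law of $K_r$ has the same limit as before. By Lemma \ref{sticks}, it suffices that the degree sequence $\D'$ of $\C_\rho$ satisfies $\D'\ply\Theta$ and $\lambda^{\D'}/\lambda\to1$ in probability.

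Let $t^\circ$ be the label of repetition $\rho+1$, so that $\s t^\circ\to\infty$ in probability. The degrees of $\C_\rho$ are those $D_v(t^\circ-)$ that are at least $2$. For $j\ge2$, the process $t^{-j}\sum_v(D_v(t))_j$ is a martingale as $t$ decreases. It has mean $S_j$, and variance at most $C_j\sum_{i=1}^jt^{-i}S_{2j-i}$. Also $S_l\le(2\s)^l$ for $l\ge3$, and $\s^2=o(S_2)$. By Doob's inequality, in probability,
\[S_2^{\D'}=(1+o(1))(t^\circ)^2S_2,\qquad S_j^{\D'}=(t^\circ)^j\big(S_j+o(\s^j)\big)\quad(j\ge3).\]
Hence $\s^{\D'}\sim\s t^\circ\to\infty$ and $\lambda^{\D'}\sim\lambda$. For $j\ge4$, $S_j^{\D'}/(\s^{\D'})^j$ has the same limit $\sum_{i\ge1}\theta_i^j$ as $S_j/\s^j$. These power sums determine $\Theta$, so $\D'\ply\Theta$. \qed

\subsection{Proof of Corollary \ref{power}}
\emph{Given degrees.} By (P1) and (P3), $\s\sim\|\mathbf c\|n^{1/\alpha}$ and $S_2\sim m_2n$. So $\D_n\ply\Theta$ and
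\[\lambda\sim\|\mathbf c\|^2m_2^{-1}n^{-(\tau-3)/(\tau-1)}.\]
The number $\psi(t)$ is at least the number of degrees larger than $\max(3,1/t)$. With (P2) and \eqref{basic}, this gives $\psi(u/\s)\ge cu^\alpha$ for $1\le u\le\s$. Hence $\lambda b^*(u/\s)\le Cu^{2-\alpha}$, and Assumption \ref{H4} holds.

We use the following result \cite[Theorem 2.3 and Remark 2.7]{JLgiant}. Under (P3) and $\E[X(X-2)]>0$, the numbers of vertices and of edges of the largest component, divided by $n$, converge in probability toward $1-g(\xi)$ and $\E[X](1-\xi^2)/2$. Here $g$ is the generating function of $X$, and $\xi$ is the largest solution in $[0,1)$ of $g'(\xi)=\E[X]\xi$. Since $g'(y)<\E[X]y$ on $(\xi,1)$, the second limit is larger than the first. So Assumption \ref{H2} holds for the uniform measure. With probability tending to $1$ only one component has surplus at least $2$, by Lemma \ref{cores}(a), so the main component is the largest one. Theorem \ref{GHP} and Proposition \ref{simple} give case (i).

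\emph{Multiplicative graphs.} Let $W=\sum_ix_i$. Consider the multigraph with a Poisson number of edges of mean $W/2$, whose endpoints are i.i.d.\ with law $x/W$, and with uniform weights in $[0,1]$. Given its degrees, it is a configuration model.

For $i\ne j$ let $q=x_ix_j/W$. The smallest weight between $i$ and $j$ has density $qe^{-qy}$ on $[0,1]$, whereas in the multiplicative graph the weight has density $1-e^{-q}$. The pairs are independent in both models, and for each pair the squared Hellinger distance is $O(q^3)$. The sum over all pairs is $O((\sum x_i^3)^2/W^3)=O(n^{6/\alpha-3})\to0$. So, as in \cite{JansonEq}, the two minimum spanning forests can be coupled to agree with probability tending to $1$.

With probability tending to $1$, the degrees of the multigraph lie between two families of independent Poisson variables of means $(1\pm n^{-1/4})x_i$. A Poisson variable of mean $y$ has $j$-th factorial moment $y^j$. So, by the law of large numbers and Markov's inequality, the degrees satisfy (P1) in probability with the same $c_i$. They also satisfy (P3), with a mixed Poisson variable $X'$ such that $\E[X']=\E[X]$ and $\E[X'(X'-1)]=\E[X^2]$.

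For $i\le an$, each Poisson variable exceeds $x_i/2$ with probability at least $c$. So, with probability close to one if $j_0$ is large, for all $j_0\le j\le an$ at least $cj/2$ of the first $j$ variables do. Together with (P1), this gives (P2). Case (i) therefore applies conditionally on the degrees.

\emph{I.i.d.\ sequences.} Realize the ordered sample as $x_i=\inf\{y\ge0:\proba(X>y)\le\Gamma_i/\Gamma_{n+1}\}$. Since $\Gamma_i/i\to1$, we have $x_i\le C(n/i)^{1/\alpha}$ for a random $C$, and (P1)--(P3) hold almost surely with $c_i=(\kappa/\Gamma_i)^{1/\alpha}$.

Finally, if $c_i=i^{-1/\alpha+o(1)}$ then $\psi^\Theta(u)=u^{\alpha+o(1)}$, and Theorem \ref{geometry}(c) gives the dimension. \qed

\subsection{Proof of Corollary \ref{complete}}
Take $n^3$ edges with i.i.d.\ uniform endpoints among $n$ vertices, and with i.i.d.\ weights. With probability tending to $1$ every pair of vertices is joined. On this event the lightest edges of the pairs are in uniform order, so the MST has the law of the MST of the complete graph.

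Given its degrees the multigraph is a configuration model, and with probability tending to $1$ all degrees are $(2+o(1))n^2$. Then $\lambda\sim n^{-1/3}$, $d_1=o(\s)$, and $\lambda b^*(u/\s)\le C\max(\lambda,1/u)$. Since $\lambda\log\s\to0$, Theorem \ref{GHP} applies with $\Theta=(1,0,0,\dots)$. \qed

\begin{remark}
The same limit appears whenever $d_1=o(\s)$ and Assumptions \ref{H1}, \ref{H2} and \ref{H4} hold. For $d$-regular graphs, $1/\lambda=(nd(d-1))^{1/3}(d-2)^{-2/3}$. For $d=3$ this is $(6n)^{1/3}$, in agreement with the constant found in \cite{ABS}.
\end{remark}

\end{document}
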